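\documentclass{amsart}

\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{df}[thm]{Definition}
\newtheorem{question}[thm]{Question}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\one}{\mathbf 1}
\newcommand{\supp}{\operatorname{supp}}

\title{M\"obius-universal sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Erd\H os similarity conjecture says that no infinite subset of $\R$ has an affine image inside every set of positive Lebesgue measure. Recently, Burgin and Yip asked whether, for every sequence decreasing to $0$, some set of positive measure avoids even all nonconstant real-analytic images of that sequence.

We show that the answer is negative, and that it suffices to add one parameter to the affine group: if $(a_n)_n$ decreases to $0$ fast enough, then every set of positive measure contains its image under a M\"obius map. In fact, every such set contains an affine copy of $\{a_n/(1+\beta a_n):\ n\in\N\}$ for all $\beta\in[0,1]$ outside a set of Hausdorff dimension zero. It follows that every infinite set of reals has an infinite M\"obius-universal subset.
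\end{abstract}

\maketitle

\section{Introduction}

Throughout, $\N=\{1,2,\ldots\}$ and $\T=\R/\Z$. The symbol $|E|$ stands for the Lebesgue measure of a subset $E$ of $\R$ or $\T$. Sets of positive measure are always assumed to be Lebesgue measurable.

We will compare three kinds of universality.

\begin{df}
Let $A\subseteq\R$.
\begin{itemize}
\item $A$ is universal if every set of positive measure contains $f[A]$ for some nonconstant affine map $f$;
\item $A$ is M\"obius-universal if every set of positive measure contains $f[A]$ for some map $f(z)=\frac{c_1z+c_2}{c_3z+c_4}$ with real coefficients, $c_1c_4\neq c_2c_3$, and no pole in $A$;
\item $A$ is analytically universal if every set of positive measure contains $f[A]$ for some nonconstant real-analytic function $f$ on an open interval containing the closure of $A$.
\end{itemize}
\end{df}

The first property implies the other two, and all finite sets have it by the Lebesgue density theorem. Erd\H os conjectured in \cite{Erdos} that no infinite set is universal (see \cite{JLM} for a survey). It is enough to consider sequences $(a_n)_n$ decreasing to $0$. Falconer in \cite{Falconer} and Eigen in \cite{Eigen} settled the case $a_{n+1}/a_n\to1$, and Kolountzakis extended their result in \cite{Kol} by a random construction. Sums of three infinite sets were treated by Bourgain in \cite{Bourgain}. The recent preprint \cite{OpenAI} (see also \cite{IY}) deals with geometric sequences, and Jiang and Xi in \cite{JX} adapted its method to all sequences with $\liminf_n a_{n+1}/a_n>0$. For rapidly decreasing sequences the conjecture is open.

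Several of these constructions work for much larger classes of maps. Burgin and Yip showed in \cite{BY} that many sequences, among them all those with $a_{n+1}/a_n\to1$, are not analytically universal. In \cite[Question 1.2]{BY} they asked whether each sequence decreasing to $0$ admits a set of positive measure containing none of its nonconstant polynomial images, and whether the same can be achieved for nonconstant real-analytic images.

The closest result in the opposite direction is due to Feng, Lai and Xiong. By \cite[Theorem 1.1]{FLX}, if $\limsup_n a_{n+1}/a_n<1$, then every set of positive measure contains an image of $(a_n)_n$ under a bi-Lipschitz map. Their map is piecewise linear with infinitely many pieces, so the terms of the sequence can be moved one at a time.

The aim of this paper is to answer the analytic question of Burgin and Yip in the negative, using a family of maps with only three parameters. We prove that if $(a_n)_n$ decreases fast enough, then every set $E$ of positive measure contains
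$$\left\{x+\frac{ta_n}{1+\beta a_n}:\ n\in\N\right\}$$
for some $x\in\R$, $t>0$ and $\beta\in[0,1]$. Thus, the analogue of the conjecture of Erd\H os for the projective group of the line is false. Moreover, $\beta$ can be any number in $[0,1]$ outside a set of Hausdorff dimension zero, which depends on $E$. Affine maps correspond to $\beta=0$, and we cannot decide whether this particular value is exceptional. So the conjecture itself is not settled here, and neither is the polynomial question of Burgin and Yip.

The plan of the proof comes from Kwela's constructions of sets which are not Haar-finite or not Haar-countable (see the proofs of \cite[Theorems 6.1 and 7.2]{Kwela}). To translate infinitely many points into one compact set, he thins them out until only a few of them are distinguished by the first $m$ digits. Then he finds the translation digit by digit, using the pigeonhole principle to keep all points visible so far away from the gaps. We keep this scheme, with one new point becoming visible at each level. However, in \cite{Kwela} the compact set is known before the thinning, while our sequence must be fixed before $E$. The gaps of $E$ at level $m$ may occupy a proportion much larger than $1/m$, and then the pigeonhole principle fails. We use it (as a union bound) only for the new point. The older points are controlled by showing that, on average over $\beta$, their further digits are almost independent.

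This independence is obtained by the degree-lowering method of Peluse \cite{Peluse}, in the form given to it by Peluse and Prendiville in \cite{PP}. The method was adapted to polynomial progressions in $\R$ in \cite{KMPW}. The principle that it needs only a Gowers norm estimate and an estimate for characters is made explicit by Frantzikinakis in \cite{Fra}. We prove in full the version that we need.

Section $2$ collects standard tools. Section $3$ contains the independence estimate. In Section $4$ we prove the main theorem for a general class of one-parameter deformations. In the last section we apply it to M\"obius maps and to entire functions, and we discuss the size of the exceptional set.

\section{Preliminaries}

Functions on $\T$ are identified with $1$-periodic functions on $\R$. We write $e(y)=e^{2\pi iy}$ and $e_\xi(y)=e(\xi y)$ for $\xi\in\Z$. A complex function is \emph{$1$-bounded} if it is Borel and its modulus is at most $1$. The maximum norm on $\R^k$ is denoted by $\|\cdot\|$.

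For $K\in\N$, the intervals $[\frac jK,\frac{j+1}K)\subseteq\T$ are called \emph{$K$-cells}. A function on $\T$ is \emph{$K$-balanced} if its integral over each $K$-cell is zero.

A \emph{gauge} is a continuous increasing function $g\colon[0,\infty)\to[0,\infty)$ with $g(0)=0$, and $\mathcal H^g$ is the associated Hausdorff measure. Let $\mathcal P_g$ be the family of Borel measures $\nu$ on $[0,1]$ of total mass at most $1$ such that $\nu(J)\leq g(|J|)$ for all intervals $J$. We need Frostman's lemma in the following form.

\begin{thm}[{see \cite[Section II]{Carleson}}]
\label{Frostman}
If $g$ is a gauge and $S\subseteq[0,1]$ is a Borel set with $\mathcal H^g(S)>0$, then there is a nonzero $\nu\in\mathcal P_g$ with $\supp\nu\subseteq S$.
\end{thm}

Next we recall the Gowers norms (see \cite[Chapter 11]{TV}). Put $\Delta_hf(y)=f(y+h)\overline{f(y)}$ for $h\in\T$, and $\Delta_h=\Delta_{h_1}\cdots\Delta_{h_s}$ for $h\in\T^s$. Then
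$$\|f\|_{U^s}^{2^s}=\int_{\T^s}\int_\T\Delta_hf(y)\,dy\,dh.$$
For $1$-bounded $f$ we have $\|f\|_{U^1}=|\int f|$, as well as
\begin{equation}
\label{gowers}
\|f\|_{U^2}^4\leq\max_{\xi\in\Z}|\hat f(\xi)|^2,\qquad
\|f\|_{U^{s+j}}^{2^{s+j}}=\int_{\T^s}\|\Delta_hf\|_{U^j}^{2^j}\,dh.
\end{equation}

For $h^0,h^1\in\T^s$ and $\alpha\in\{0,1\}^s$ let $h^\alpha=(h_1^{\alpha_1},\ldots,h_s^{\alpha_s})$ and $|\alpha|=\sum_i\alpha_i$. We write $\Sigma h=h_1+\ldots+h_s$ and denote complex conjugation by $\mathcal C$. Suppose that $G,b_1,\ldots,b_s$ are $1$-bounded functions on $\T^s$ and $b_i$ does not depend on the $i$th coordinate. Then $s$ applications of the Cauchy--Schwarz inequality give the well-known box inequality
\begin{equation}
\label{box}
\left|\int_{\T^s}Gb_1\cdots b_s\right|^{2^s}\leq\int_{\T^s}\int_{\T^s}\prod_{\alpha\in\{0,1\}^s}\mathcal C^{|\alpha|}G(h^\alpha)\,dh^0\,dh^1.
\end{equation}
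If $G(h)=f(y+\Sigma h)$ for a fixed $y$, then the right hand side equals $\|f\|_{U^s}^{2^s}$.

The following lemma is a variant of the usual generalized von Neumann inequality.

\begin{lem}
\label{linear}
Let $0<r\leq1$ and let $c_1,\ldots,c_n\in\R$ satisfy $|c_i-c_1|\geq r$ for $i>1$. If $f_1,\ldots,f_n$ are $1$-bounded on $\T$, and $w$ is $1$-bounded on $\R$ and vanishes outside $[1,2]$, then
$$\left|\int_\R\int_\T w(t)\prod_{i=1}^nf_i(x+tc_i)\,dx\,dt\right|\leq\frac3r\|f_1\|_{U^n}.$$
\end{lem}

\begin{proof}
We use induction on $n$, the case $n=1$ being clear. Let $n>1$. Replacing $x$ by $x-tc_n$, we may assume that $c_n=0$, so $|c_1|\geq r$. By the Cauchy--Schwarz inequality in $x$, the square of the left hand side is at most
$$\int_{-1}^1\int_\R\int_\T w(t+h)\overline{w(t)}\prod_{i<n}(\Delta_{hc_i}f_i)(x+tc_i)\,dx\,dt\,dh.$$
By the inductive hypothesis and periodicity, this is at most
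$$\frac3r\int_{-1}^1\|\Delta_{hc_1}f_1\|_{U^{n-1}}\,dh\leq\frac3r\cdot\frac{2|c_1|+1}{|c_1|}\int_\T\|\Delta_hf_1\|_{U^{n-1}}\,dh\leq\frac9{r^2}\|f_1\|_{U^n}^2.$$
The last step uses Jensen's inequality and (\ref{gowers}).
\end{proof}

\section{Spread systems}

By a \emph{modulus} we mean a nondecreasing function $\kappa\colon(0,\infty)\to[0,1]$ with $\lim_{r\to0}\kappa(r)=0$.

\begin{df}
Let $\kappa$ be a modulus, $\nu$ a Borel measure on $[0,1]$ of total mass at most $1$, and $R=(R_1,\ldots,R_k)\colon[0,1]\to\R^k$ a Borel map. The system $(\nu,R)$ is $\kappa$-spread if
$$\nu\left(\{\beta:\ |\xi\cdot R(\beta)-c|\leq r\|\xi\|\}\right)\leq\kappa(r)$$
for all $\xi\in\R^k\setminus\{0\}$, $c\in\R$ and $r>0$.
\end{df}

In this section $(\nu,R)$ is a $\kappa$-spread system, $F$ is a $1$-bounded function on $\T\times[1,2]$ and $f_1,\ldots,f_k$ are $1$-bounded functions on $\T$. We study the averages
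$$\Lambda(F;f_1,\ldots,f_k)=\int_{[0,1]}\int_1^2\int_\T F(x,t)\prod_{i=1}^kf_i(x+tR_i(\beta))\,dx\,dt\,d\nu(\beta).$$

\begin{thm}
\label{smoothing}
For every $\delta>0$ there is $K_0$, depending only on $k$, $\kappa$ and $\delta$, such that $|\Lambda(F;f_1,\ldots,f_k)|\leq\delta$ whenever some $f_i$ is $K$-balanced with $K\geq K_0$.
\end{thm}

The proof requires three lemmas. Until the end of this section, $X\gtrsim1$ (respectively, $X\lesssim1$) means that $X$ is bounded from below (from above) by a positive constant depending only on $k$, $\kappa$ and $\delta$.

\begin{lem}
\label{control}
If $|\Lambda(F;f_1,\ldots,f_k)|\geq\delta$, then $\|f_i\|_{U^{2k}}\gtrsim1$ for each $i$.
\end{lem}

\begin{proof}
By the Cauchy--Schwarz inequality in $(x,t)$, the number $\delta^2$ is at most
$$\iint\left|\int_1^2\int_\T\prod_{j=1}^kf_j(x+tR_j(\beta))\overline{f_j(x+tR_j(\beta'))}\,dx\,dt\right|d\nu(\beta)\,d\nu(\beta').$$
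Fix $r\in(0,1]$ with $2k\kappa(r)\leq\delta^2/2$. Consider the pairs $(\beta,\beta')$ such that $R_i(\beta)$ is within $r$ of some $R_j(\beta)$ with $j\neq i$, or of some $R_j(\beta')$. As the system is $\kappa$-spread, these pairs form a set of measure at most $2k\kappa(r)$. Lemma \ref{linear} applies to all other pairs. Hence $\delta^2/2\leq\frac3r\|f_i\|_{U^{2k}}$.
\end{proof}

Put $\sigma(0)=1$ and $\sigma(N)=\min\{1,\kappa(N^{-1/2})+N^{-1/2}\}$ for $N\in\N$. Then $\sigma$ is nonincreasing and tends to $0$.

\begin{lem}
\label{characters}
For all $\xi_2,\ldots,\xi_k\in\Z$ we have
$$|\Lambda(F;f_1,e_{\xi_2},\ldots,e_{\xi_k})|^2\leq\sum_{\xi_1\in\Z}|\hat f_1(\xi_1)|^2\,\sigma(\|(\xi_1,\ldots,\xi_k)\|).$$
\end{lem}

\begin{proof}
Write $\xi=(\xi_1,\ldots,\xi_k)$. The Cauchy--Schwarz inequality in $(x,t)$ and Parseval's identity in $x$ give the required bound with $\sigma(\|\xi\|)$ replaced by
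$$\int_1^2\left|\int e(t\,\xi\cdot R(\beta))\,d\nu(\beta)\right|^2dt\leq\iint\min\left\{1,\frac1{|\xi\cdot R(\beta)-\xi\cdot R(\beta')|}\right\}d\nu(\beta)\,d\nu(\beta').$$
The last integral is at most $1$. If $\xi\neq0$, put $r=\|\xi\|^{-1/2}$. The denominator exceeds $r\|\xi\|=1/r$ outside a set of pairs of measure at most $\kappa(r)$. So the integral is also at most $\kappa(r)+r$.
\end{proof}

The next lemma is the degree-lowering step. Its proof follows the pattern of \cite{PP}.

\begin{lem}
\label{replace}
Let $1\leq l\leq k$. Suppose that $f_i=e_{\xi_i}$ for all $i>l$ and $|\Lambda(F;f_1,\ldots,f_k)|\geq\delta$. Then there is $\xi_l\in\Z$ with
$$|\Lambda(F;f_1,\ldots,f_{l-1},e_{\xi_l},\ldots,e_{\xi_k})|\gtrsim1.$$
\end{lem}

\begin{proof}
We use induction on $l$, for all $\delta>0$ simultaneously. Applying the inductive hypothesis for $l-1,\ldots,1$ (there is nothing to apply if $l=1$) and then Lemma \ref{characters}, we obtain, for all $1$-bounded $F',f_1',\ldots,f_{l-1}'$ and all $n\in\Z$,
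\begin{equation}
\label{major}
|\Lambda(F';f_1',\ldots,f_{l-1}',e_n,1,\ldots,1)|\gtrsim1\ \Longrightarrow\ |n|\lesssim1.
\end{equation}

For $p=(t,\beta)$ write $dp=dt\,d\nu(\beta)$ and define $1$-bounded functions on $\T$ by
$$D_p(y)=F(y-tR_l(\beta),t)\prod_{i\neq l}f_i(y-tR_l(\beta)+tR_i(\beta)),\qquad D(y)=\int D_p(y)\,dp.$$
For any $1$-bounded $f$, the integral $\int_\T fD$ is the value of $\Lambda$ with $f$ in place of $f_l$. Taking $f=f_l$, we see that $\int|D|^2\geq\delta^2$. Taking $f=\overline D$ and using Lemma \ref{control}, we get $\|D\|_{U^{2k}}\gtrsim1$. We will prove that
\begin{equation}
\label{lower}
\|D\|_{U^{s+2}}\gtrsim1\ \Longrightarrow\ \|D\|_{U^{s+1}}\gtrsim1
\end{equation}
for $1\leq s\leq2k-2$. It will follow that $\|D\|_{U^2}\gtrsim1$. Then (\ref{gowers}) gives $\xi_l\in\Z$ with $|\int e_{\xi_l}D|\gtrsim1$, which is our assertion.

Assume that $\|D\|_{U^{s+2}}\gtrsim1$. By (\ref{gowers}), there are a Borel set $H\subseteq\T^s$ of measure $\gtrsim1$ and a Borel map $\phi\colon\T^s\to\Z$ such that
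\begin{equation}
\label{large}
\left|\int_\T\Delta_hD(y)\,e(\phi(h)y)\,dy\right|\gtrsim1\quad\text{for all }h\in H.
\end{equation}
Hence, for a suitable $1$-bounded function $u$ vanishing outside $H$,
$$\int_\T\int_{\T^s}u(h)\,e(\phi(h)y)\,\Delta_hD(y)\,dh\,dy\gtrsim1.$$
The product $\Delta_hD(y)$ consists of the factor $D(y+\Sigma h)=\int D_p(y+\Sigma h)\,dp$ and of factors each of which is independent of some coordinate of $h$. For fixed $y$ and $p$ apply (\ref{box}) to $G(h)=u(h)e(\phi(h)y)D_p(y+\Sigma h)$. After integrating in $(y,p)$ and using Jensen's inequality, we get
\begin{equation}
\label{interchange}
\int_{\T^s}\int_{H}|J(h^0,h^1)|\,dh^0\,dh^1\gtrsim1,
\end{equation}
where, with $n(h^0,h^1)=\sum_\alpha(-1)^{|\alpha|}\phi(h^\alpha)$,
$$J(h^0,h^1)=\int\int_\T e(n(h^0,h^1)y)\prod_\alpha\mathcal C^{|\alpha|}D_p(y+\Sigma h^\alpha)\,dy\,dp.$$

For fixed $h^0$ and $h^1$ put
$$F'(x,t)=\prod_\alpha\mathcal C^{|\alpha|}F(x+\Sigma h^\alpha,t),\qquad f_i'(y)=\prod_\alpha\mathcal C^{|\alpha|}f_i(y+\Sigma h^\alpha).$$
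If $i>l$, then $f_i'$ is a constant of modulus $1$, because $f_i$ is a character and $s\geq1$. Therefore,
$$|J(h^0,h^1)|=|\Lambda(F';f_1',\ldots,f_{l-1}',e_{n(h^0,h^1)},1,\ldots,1)|.$$
By (\ref{major}) and (\ref{interchange}), we have $|n(h^0,h^1)|\lesssim1$ on a subset of $H\times\T^s$ of measure $\gtrsim1$. The pigeonhole principle and Fubini's theorem give $n_0\in\Z$, $h^1\in\T^s$ and a set $H'\subseteq H$ of measure $\gtrsim1$ such that
$$\phi(h^0)=n_0-\sum_{\alpha\neq0}(-1)^{|\alpha|}\phi(h^\alpha)\quad\text{for all }h^0\in H'.$$
If $\alpha_i=1$, then $h^\alpha$ does not depend on $h_i^0$. So on $H'$ we have $\phi=\phi_1+\ldots+\phi_s$, where $\phi_i\colon\T^s\to\Z$ is Borel and independent of the $i$th coordinate. Now (\ref{large}) shows that the quantity
\begin{multline*}
\int_{\T^s}\left|\int_\T\Delta_hD(y)\prod_{i=1}^se(\phi_i(h)y)\,dy\right|^2dh\\
=\int_\T\left(\int_{\T^s}\int_\T\Delta_{h'}\Delta_hD(y)\prod_{i=1}^se(\phi_i(h)h')\,dh'\,dh\right)dy
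\end{multline*}
is $\gtrsim1$. In the last integrand, each factor other than $D(y+\Sigma h+h')$ is independent of one of the variables $h_1,\ldots,h_s,h'$. By (\ref{box}), the expression in parentheses has modulus at most $\|D\|_{U^{s+1}}$. This proves (\ref{lower}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{smoothing}]
Permuting the coordinates of $R$, we may assume that $f_1$ is $K$-balanced. Suppose that $|\Lambda(F;f_1,\ldots,f_k)|>\delta$. We need to show that $K\lesssim1$. Lemma \ref{replace}, applied for $l=k,\ldots,2$, and Lemma \ref{characters} give
$$\sum_{\xi\in\Z}|\hat f_1(\xi)|^2\sigma(|\xi|)\geq c$$
for some $c\gtrsim1$. Since $e_\xi$ varies by at most $2\pi|\xi|/K$ on each $K$-cell, we have $|\hat f_1(\xi)|\leq2\pi|\xi|/K$. Choose $N\lesssim1$ with $\sigma(N)\leq c/2$. By Parseval's identity, the terms with $|\xi|>N$ contribute at most $c/2$. Thus, $c/2\leq(2N+1)(2\pi N/K)^2$, and so $K\lesssim1$.
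\end{proof}

\section{Deformed sequences}

Only the following properties of the function $\frac1{1+\beta z}$ will be used.

\begin{df}
A continuous function $q\colon[0,1]^2\to(0,1]$ is a kernel if:
\begin{itemize}
\item $q(0,\beta)=1$ for all $\beta\in[0,1]$;
\item for any pairwise distinct $z_0,\ldots,z_m\in[0,1]$ and any nonzero $\lambda\in\R^{m+1}$, the function $\beta\mapsto\sum_{i=0}^m\lambda_iq(z_i,\beta)$ has only finitely many zeros in $[0,1]$.
\end{itemize}
\end{df}

Fix a kernel $q$ and a gauge $g$ for the whole section. Let $\Omega=\T\times[1,2]\times[0,1]$. For $a\in[0,1]$ define $y_a\colon\Omega\to\T$ by
$$y_a(x,t,\beta)=x+t\,a\,q(a,\beta).$$
Given $\nu\in\mathcal P_g$, we equip $\Omega$ with the measure $d\mu=dx\,dt\,d\nu(\beta)$.

In the next lemma it is essential that $K_0$ does not depend on $b$. This is the reason for the arbitrary function $F$ in Theorem \ref{smoothing}.

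\begin{lem}
\label{decouple}
For all $\ell\in\N$ and $\delta\in(0,1)$ there are $K_0\in\N$ and $\eta>0$ with the following property. Suppose that:
\begin{itemize}
\item $\nu\in\mathcal P_g$, $1\leq m\leq\ell$ and $0<b\leq\eta$;
\item the distances between the points $0,a_1,\ldots,a_m\in[0,1]$ are at least $2^{-\ell}$;
\item $G$ is $1$-bounded on $\T^2$, the functions $f_1,\ldots,f_m$ are $1$-bounded on $\T$, and some $f_n$ is $K$-balanced with $K\geq K_0$.
\end{itemize}
Then
$$\left|\int_\Omega G(x,y_b)\prod_{n=1}^mf_n(y_{a_n})\,d\mu\right|\leq\delta.$$
\end{lem}

\begin{proof}
It suffices to treat each $m\leq\ell$ separately. Let $\kappa(r)$ be the supremum of
$$\nu\left(\left\{\beta:\ \Big|\sum_{i=0}^m\lambda_iq(z_i,\beta)\Big|\leq2^\ell r\right\}\right)$$
over all $\nu\in\mathcal P_g$, all $\lambda$ with $\|\lambda\|=1$ and all $z_0,\ldots,z_m\in[0,1]$ at mutual distances at least $2^{-\ell-1}$.

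We claim that $\kappa$ is a modulus. Otherwise there are $c>0$, $r_j\to0$ and triples $(\nu_j,\lambda^j,z^j)$ for which the displayed measure is at least $c$. Passing to a subsequence, we may assume that $\lambda^j\to\lambda$ and $z^j\to z$. The corresponding linear combinations converge uniformly to the function $\sum_i\lambda_iq(z_i,\cdot)$, which has finitely many zeros. Cover these zeros by open intervals $J$ with $\sum_Jg(|J|)<c$. For large $j$ the displayed set lies in the union of these intervals, so its $\nu_j$-measure is less than $c$. This contradiction proves the claim.

Choose $\eta\in(0,2^{-\ell-1}]$ such that $q\geq1-\delta/8$ on $[0,\eta]\times[0,1]$. Let $K_0$ be given by Theorem \ref{smoothing} for $m$, $\kappa$ and $\delta/2$. For data as in the statement, define
$$R_n(\beta)=\frac{a_nq(a_n,\beta)}{q(b,\beta)},\qquad F(x,t)=G(x,x+tb).$$
If $\xi\neq0$ and $|\xi\cdot R(\beta)-c|\leq r\|\xi\|$, then
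$$\Big|\sum_{n=1}^m\xi_na_nq(a_n,\beta)-cq(b,\beta)\Big|\leq r\|\xi\|.$$
The vector of coefficients of this combination has norm at least $2^{-\ell}\|\xi\|$, and the points $b,a_1,\ldots,a_m$ are at mutual distances at least $2^{-\ell-1}$. Hence, $(\nu,R)$ is $\kappa$-spread and $|\Lambda(F;f_1,\ldots,f_m)|\leq\delta/2$.

Finally, fix $x$ and $\beta$. Put $\theta=q(b,\beta)$ and $\Phi(t)=G(x,x+tb)\prod_nf_n(x+tR_n(\beta))$ for $t\in\R$. The integrand in $\Lambda$ is $\Phi(t)$, while the integrand in the statement is $\Phi(\theta t)$. As $\int_1^2\Phi(\theta t)\,dt=\frac1\theta\int_\theta^{2\theta}\Phi(t)\,dt$ and $|\Phi|\leq1$, we have
$$\left|\int_1^2\Phi(\theta t)\,dt-\int_1^2\Phi(t)\,dt\right|\leq4(1-\theta)\leq\frac\delta2.$$
It remains to integrate in $x$ and $\beta$.
\end{proof}

Now we can prove our main result.

\begin{thm}
\label{main}
For every kernel $q$ and every gauge $g$ there is a function $\Theta\colon(0,1]\to(0,1]$, with $\Theta(a)\leq a/2$, such that the following holds. Let $(a_n)_n\subseteq(0,1]$ satisfy $a_{n+1}\leq\Theta(a_n)$ for all $n\in\N$, and put
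$$A_\beta=\{0\}\cup\{a_nq(a_n,\beta):\ n\in\N\}.$$
Then, for every $E\subseteq\R$ of positive measure, the set
$$S(E)=\{\beta\in[0,1]:\ x+tA_\beta\not\subseteq E\text{ for all }x\in\R\text{ and }t>0\}$$
satisfies $\mathcal H^g(S(E))=0$.
\end{thm}

\begin{proof}
We divide the argument into five steps.

\textbf{Step $1$: Choice of the function $\Theta$. }

For $\ell\in\N$ put
$$N(\ell)=2^{(\ell+1)^2},\qquad\delta(\ell)=\frac{2^{-\ell}}{\ell\,N(\ell)^\ell}.$$
Let $K(\ell)$ and $\eta(\ell)$ be the numbers given by Lemma \ref{decouple} for $\ell$ and $\delta(\ell)$. Enlarging $K(\ell)$ if necessary, we may assume that $(K(\ell))_\ell$ is a strictly increasing sequence of powers of $2$. For $a\in(0,1]$ define
$$\Theta(a)=\min\left\{\frac a2,\ \eta(\ell),\ \frac{\delta(\ell)}{4K(\ell)}\right\},\quad\text{where }\ell=\left\lceil\log_2\frac2a\right\rceil.$$

Let $(a_n)_n$ be as in the statement. Denote $\ell_m=\lceil\log_2\frac2{a_m}\rceil$, $K_m=K(\ell_m)$, $N_m=N(\ell_m)$ and $\delta_m=\delta(\ell_m)$. Since $a_{n+1}\leq a_n/2$ for all $n$, the sequence $(\ell_m)_m$ is strictly increasing, so $\ell_m\geq m$. For the same reason, the distances between $0,a_1,\ldots,a_m$ are at least $a_m\geq2^{-\ell_m}$. Moreover,
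\begin{equation}
\label{parameters}
a_{m+1}\leq\eta(\ell_m),\qquad2a_{m+1}K_m\leq\frac{\delta_m}2,\qquad mN_m^m\delta_m\leq2^{-m}.
\end{equation}
Note also that each $K_m$-cell is a union of $K_{m+1}$-cells.

\textbf{Step $2$: Reduction to the circle. }

In the remaining steps we will prove the following statement.
\begin{itemize}
\item[$(*)$] For each nonzero $\nu\in\mathcal P_g$ there is $\varepsilon>0$ such that, for every compact $E\subseteq\T$ with $|E|>1-\varepsilon$, some point $(x,t,\beta)\in\Omega$ with $\beta\in\supp\nu$ satisfies $x\in E$ and $y_{a_n}(x,t,\beta)\in E$ for all $n\in\N$.
\end{itemize}
Let us first deduce the theorem from it. Shrinking $E\subseteq\R$ can only enlarge $S(E)$, so we may assume that $E$ is compact. The complement of $S(E)$ in $[0,1]$ is the union, over $j\in\N$, of the projections of the sets
$$\{(x,t,\beta)\in\R\times[1/j,j]\times[0,1]:\ x+tA_\beta\subseteq E\}.$$
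These sets are compact, as $q$ is continuous and $0\in A_\beta$. Hence, $S(E)$ is a $G_\delta$ set.

Suppose that $\mathcal H^g(S(E))>0$. By Theorem \ref{Frostman}, there is a nonzero $\nu\in\mathcal P_g$ with $\supp\nu\subseteq S(E)$. Take $\varepsilon$ from $(*)$. Replacing $E$ by its image under an increasing affine map does not change $S(E)$. So, by the Lebesgue density theorem, we may assume that $|[0,3]\setminus E|<\varepsilon$. Choose a compact set
$$E'\subseteq\{y\in(0,1):\ y,\ y+1,\ y+2\in E\}$$
with $|E'|>1-\varepsilon$, and apply $(*)$ to $E'$ regarded as a subset of $\T$. Represent the resulting $x$ by a number in $[0,1)$. Every element of $x+tA_\beta$ lies in $[0,3)$ and has fractional part in $E'$, so it belongs to $E$. This contradicts $\beta\in\supp\nu\subseteq S(E)$.

\textbf{Step $3$: Construction of the weights. }

Fix a nonzero $\nu\in\mathcal P_g$ and let $v=\nu([0,1])$. Choose $m_0\in\N$ with $2^{2-m_0}\leq v/4$ and put $\varepsilon=1/(8K_{m_0})$. Let $E\subseteq\T$ be compact with $|E|>1-\varepsilon$.

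Put $E_{m_0}=\T$. For $m\geq m_0$ let $E_{m+1}$ be the union of those $K_{m+1}$-cells $I\subseteq E_m$ for which $|I\cap E|\geq2^{-m-1}|I|$. Denote
$$B_m=E_m\setminus E_{m+1},\qquad E_\infty=\bigcap_{m\geq m_0}E_m.$$
The cells discarded in this process are pairwise disjoint, and at least half of each of them lies outside $E$. Thus, $|E_\infty|\geq1-2\varepsilon\geq\frac34$.

Each $K_m$-cell $I\subseteq E_m$ satisfies $|I\cap E|\geq2^{-m}|I|$ (for $m=m_0$ this follows from the choice of $\varepsilon$). The part of $E$ lying in $I\cap B_m$ has measure at most $2^{-m-1}|I|$. Therefore, $|I\cap E_{m+1}|\geq2^{-m-1}|I|$. Define $\rho_m\colon\T\to[0,2^{m+1}]$ by
$$\rho_m=\frac{|I|}{|I\cap E_{m+1}|}\one_{E_{m+1}}\quad\text{on each $K_m$-cell }I\subseteq E_m,$$
and $\rho_m=1$ outside $E_m$. Then $\rho_m$ is constant on $K_{m+1}$-cells and has mean $1$ on each $K_m$-cell.

For $m\geq m_0$ and $1\leq n\leq m$ we define functions $u_{n,m}$ on $\T$ inductively. We start with $u_{n,m_0}=1$ and put
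$$u_{n,m+1}=u_{n,m}\rho_m\quad\text{for }n\leq m,\qquad u_{m+1,m+1}=\one_{E_{m+1}}.$$
An immediate induction shows that:
\begin{itemize}
\item[(a)] $u_{n,m}$ is constant on $K_m$-cells and vanishes outside $E_m$;
\item[(b)] $0\leq u_{n,m}\leq2^{m^2}$;
\item[(c)] $u_{n,m+1}-u_{n,m}$ is $K_m$-balanced for $n\leq m$.
\end{itemize}
Finally, let
$$W_m=\prod_{n=1}^mu_{n,m}(y_{a_n}),\qquad\psi_m=\one_{E_\infty}-\one_{E_m\setminus E_\infty},\qquad Z_m=\int_\Omega\psi_m(x)W_m\,d\mu.$$
The weight $W_m$ keeps the first $m$ points in $E_m$. The negative part of $\psi_m$ accounts in advance for the mass which will be lost when later points fall into gaps. Observe that $Z_{m_0}=v(2|E_\infty|-1)\geq v/2$.

\textbf{Step $4$: $Z_{m+1}\geq Z_m-2^{1-m}$ for all $m\geq m_0$. }

Put $b=a_{m+1}$ and $G(x,y)=\psi_{m+1}(x)\one_{E_{m+1}}(y)$. Then
$$Z_{m+1}=\int_\Omega G(x,y_b)\prod_{n=1}^mu_{n,m+1}(y_{a_n})\,d\mu.$$

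We deal with the old points first. Replace the functions $u_{n,m+1}$ by $u_{n,m}$, one at a time. By (b) and (c), each replacement changes the integral by an integral of the same form, in which all $m$ functions are bounded in modulus by $N_m$ and one of them is $K_m$-balanced. By Lemma \ref{decouple} and (\ref{parameters}),
\begin{equation}
\label{old}
\left|Z_{m+1}-\int_\Omega G(x,y_b)W_m\,d\mu\right|\leq mN_m^m\delta_m\leq2^{-m}.
\end{equation}

Now we turn to the new point. Let $\chi(x,y)=1$ if $x$ and $y$ lie in different $K_m$-cells, and $\chi(x,y)=0$ otherwise. Then
\begin{equation}
\label{union}
G(x,y)\geq\psi_{m+1}(x)-\one_{B_m}(y)-\chi(x,y).
\end{equation}
Indeed, $G(x,y)\geq\psi_{m+1}(x)$ unless $x\in E_\infty$ and $y\notin E_{m+1}$. In that case either $\chi(x,y)=1$ or $y\in B_m$, so the right hand side of (\ref{union}) is at most $0=G(x,y)$.

Fix $t$ and $\beta$, and treat $W_m$ as a function of $x$, with values in $[0,N_m^m]$. We have $y_b=x+s$, where $s\in[0,2b]$ does not depend on $x$. By (\ref{parameters}), the set of $x$ with $\chi(x,x+s)=1$ has measure at most $K_ms\leq\delta_m/2$. Hence,
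$$\int_\T\chi(x,x+s)W_m(x)\,dx\leq\frac{N_m^m\delta_m}2.$$
For the same reason, (a) implies that $W_m(x-s)=W_m(x)$ outside a set of measure at most $m\delta_m/2$. Thus,
\begin{align*}
\int_\T\one_{B_m}(x+s)W_m(x)\,dx&=\int_\T\one_{B_m}(x)W_m(x-s)\,dx\\
&\leq\int_\T\one_{B_m}(x)W_m(x)\,dx+\frac{mN_m^m\delta_m}2.
\end{align*}
Integrate both estimates in $t$ and $\beta$. Using (\ref{union}) and the identity $\psi_{m+1}-\one_{B_m}=\psi_m$, we obtain
$$\int_\Omega G(x,y_b)W_m\,d\mu\geq Z_m-\frac{(m+1)N_m^m\delta_m}2\geq Z_m-2^{-m}.$$
Together with (\ref{old}), this completes the step.

\textbf{Step $5$: Passing to the limit. }

By Step $4$, for every $m\geq m_0$ we have $Z_m\geq\frac v2-2^{2-m_0}>0$. So there is a point $p_m\in\T\times[1,2]\times\supp\nu$ at which $\psi_m(x)W_m>0$. Its first coordinate lies in $E_\infty\subseteq E_m$ and, by (a), $y_{a_n}(p_m)\in E_m$ for all $n\leq m$. Every point of $E_m$ is within $1/K_m$ of $E$, since each $K_m$-cell of $E_m$ meets $E$.

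Let $(x,t,\beta)$ be the limit of a convergent subsequence of $(p_m)_m$. Then $\beta\in\supp\nu$. As $E$ is closed, $K_m\to\infty$ and the maps $y_{a_n}$ are continuous, we get $x\in E$ and $y_{a_n}(x,t,\beta)\in E$ for all $n$. This proves $(*)$ and the theorem.
\end{proof}

\section{M\"obius-universal sets}

Our first corollary answers the analytic part of \cite[Question 1.2]{BY}.

\begin{cor}
\label{mobius}
There is $\Theta\colon(0,1]\to(0,1]$, with $\Theta(a)\leq a/2$, such that the following holds. Let $(a_n)_n\subseteq(0,1]$ satisfy $a_{n+1}\leq\Theta(a_n)$ for all $n$, let $A=\{0\}\cup\{a_n:\ n\in\N\}$, and let $E\subseteq\R$ have positive measure. Then, for all $\beta\in[0,1]$ outside a set of Hausdorff dimension zero:
\begin{itemize}
\item[(i)] $E$ contains $f[A]$ for some map $f(z)=x+\frac{tz}{1+\beta z}$ with $t>0$;
\item[(ii)] $E$ contains $f[A]$ for some map $f(z)=x+tze^{-\beta z}$ with $t>0$.
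\end{itemize}
In particular, $A$ is M\"obius-universal. It is also analytically universal, even if only entire functions are allowed.
\end{cor}

\begin{proof}
Both $\frac1{1+\beta z}$ and $e^{-\beta z}$ are kernels. Indeed, in each case distinct values of $z\in[0,1]$ give linearly independent functions of $\beta$, which are analytic on a neighborhood of $[0,1]$. So their nontrivial linear combinations have finitely many zeros in $[0,1]$.

Apply Theorem \ref{main} to these two kernels and the gauge $g(r)=1/\log(2+\frac1r)$, and let $\Theta$ be the minimum of the two resulting functions. For each $d>0$ we have $r^d\leq g(r)$ for small $r$. Thus, every $\mathcal H^g$-null set has Hausdorff dimension zero.
\end{proof}

Some assumption on the rate of decrease is necessary, by the result of \cite{BY} quoted in the Introduction. However, it can always be met by passing to a subset.

\begin{cor}
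Every infinite subset of $\R$ has an infinite M\"obius-universal subset.
\end{cor}

\begin{proof}
An infinite set contains a strictly monotone sequence $(z_n)_n$. If its limit $c$ is finite, let $h(z)=\pm(z-c)$, and otherwise let $h(z)=\pm1/z$. Choose the sign so that $h(z_n)>0$ for large $n$. As $h(z_n)\to0$, there is a subsequence such that $a_j=h(z_{n_j})$ satisfies the assumption of Corollary \ref{mobius}. Since M\"obius maps are closed under composition, the set $\{z_{n_j}:\ j\in\N\}$ is M\"obius-universal.
\end{proof}

The limit of the embedded sequence can be placed almost anywhere.

\begin{cor}
Let $A$ and $E$ be as in Corollary \ref{mobius}. Then for almost every $x\in E$ there is a M\"obius map $f$ with $f(0)=x$ and $f[A]\subseteq E$.
\end{cor}

\begin{proof}
By inner regularity, we may assume that $E$ is compact. Let $X$ be the set of all values $f(0)$, where $f(z)=x+\frac{tz}{1+\beta z}$, $t>0$, $\beta\in[0,1]$ and $f[A]\subseteq E$. As in Step $2$ above, $X$ is $\sigma$-compact. If $|E\setminus X|>0$, then Corollary \ref{mobius} gives such a map with $f[A]\subseteq E\setminus X$. This is impossible, as $0\in A$ and $f(0)\in X$.
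\end{proof}

The exceptional set in Theorem \ref{main} is null for any Hausdorff measure chosen in advance. The next observation shows that one cannot prove that it is always countable, or even always meager, without refuting the conjecture of Erd\H os.

\begin{prop}
Assume that no infinite set is universal. Then, in the setting of Theorem \ref{main}, there is a compact set $E$ of positive measure such that $S(E)$ is comeager in $[0,1]$.
\end{prop}

\begin{proof}
Let $(\beta_j)_{j\in\N}$ enumerate the rationals in $[0,1]$. Each $A_{\beta_j}$ is infinite, so some set of positive measure contains no affine copy of it. By the Lebesgue density theorem and inner regularity, this set can be taken to be a compact subset of $[0,1]$ of measure greater than $1-4^{-j}$. Let $E$ be the intersection of these compact sets. Then $|E|>0$ and $S(E)$ contains every $\beta_j$. By Step $2$ of the proof of Theorem \ref{main}, $S(E)$ is a $G_\delta$ set, so it is comeager.
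\end{proof}

If $q(z,\beta)$ is a polynomial in $z$ of bounded degree, then the functions $q(z,\cdot)$ span a finite-dimensional space, so $q$ is not a kernel. For this reason our argument does not reach the polynomial part of \cite[Question 1.2]{BY}, and we do not know the answer to the following.

\begin{question}
Are there $d\in\N$ and an infinite set $A\subseteq\R$ such that every set of positive measure contains $P[A]$ for some nonconstant polynomial $P$ of degree at most $d$?
\end{question}

\end{document}
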